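\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\crs}{\operatorname{cr}}

\begin{document}

\title[Self-crossing Cannon--Thurston maps]{Anosov flows from
  self-crossing Cannon--Thurston maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  We construct closed hyperbolic three-manifolds with a group invariant
  sphere-filling curve which crosses itself transversally, and so does
  not come from any quasigeodesic flow. This gives infinitely many
  commensurability classes of Anosov flows in dimension four which
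  contain no suspension and none of the examples built from
  pseudo-Anosov flows by Fenley, Mann and Potrie.
\end{abstract}

\maketitle

\section{Introduction}

Every Anosov flow on a closed four-manifold has codimension one, and
Verjovsky's conjecture~\cite{Ve} predicted that all of them are
suspensions up to orbit equivalence. This is now known to be false, and
the problem has become that of finding all the examples. Let
$M=\bH^3/\Gamma$ be a closed hyperbolic three-manifold and let
$S^2=\partial\bH^3$. A \emph{Cannon--Thurston map} for $M$ consists of an
action of $\Gamma$ by homeomorphisms on a circle $S$ and a continuous
equivariant map $f:S\to S^2$. Such a map is necessarily onto. We call it
\emph{minimal} if every orbit in $S$ is dense. It determines a flow
$\phi_f$ on the circle bundle $V_f=(\bH^3\times S)/\Gamma$, which moves
the points of the horizontal leaf $\bH^3\times\{x\}$ at unit speed along
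the geodesics directed towards $f(x)$. Two flows are \emph{commensurable}
if they have orbit equivalent finite covers. We say that two points
$x,x'\in S$ \emph{cross} if $f(x)=f(x')$ and some neighbourhood of this
point is identified with $\bR^2$ in such a way that:
\begin{itemize}
\item the point $f(x)$ is the origin;
\item $f$ sends the points just before and just after $x$ into two
  opposite open quadrants;
\item $f$ sends the points just before and just after $x'$ into the other
  two open quadrants.
\end{itemize}

Ghys~\cite{Gh} proved Verjovsky's conjecture under additional assumptions
of regularity. Fenley, Mann and Potrie~\cite{FMP} disproved it by showing
that $\phi_f$ is a topological Anosov flow whenever $f$ is minimal, and
that it has a smooth Anosov model if $f$ is injective almost everywhere.
The maps to which they apply this result come from flows on $M$. The
first of these were found by Cannon and Thurston~\cite{CT} for
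suspensions of pseudo-Anosov homeomorphisms. Fenley~\cite{Fe12,Fe16}
extended the construction to quasigeodesic pseudo-Anosov flows, and
Frankel~\cite{Fr} to all quasigeodesic flows. Frankel and
Landry~\cite{FL} showed that every quasigeodesic flow can be deformed to
a pseudo-Anosov one. In the opposite direction, Calegari and
Loukidou~\cite{CL} studied the curves which take every closed arc to a
closed disk, with the endpoints on its boundary. They proved that the
invariant curves of this kind correspond exactly to pseudo-Anosov flows
without perfect fits. Buckminster~\cite{Bu} obtained Cannon--Thurston
maps for certain universal circles of Anosov foliations.

The classification of Cannon--Thurston maps is raised as a question
in~\cite[\S1]{FMP}. The results above suggest that they might all come
from flows. In that case the Anosov flows $\phi_f$ would be governed by
the theory of pseudo-Anosov flows in dimension three. Our aim here is to
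show that this is not so. A curve which comes from a flow touches itself
but never crosses itself, and we build invariant curves with crossings in
every arc.

\section{Results \& Plan of the Proof}

We say that a Cannon--Thurston map \emph{comes from a flow} if it is the
curve associated to a quasigeodesic flow (Theorem~\ref{thm:frankel}
below), possibly composed with a finite covering of the circle. Our two
main results are as follows.

\begin{maintheorem}\label{thm:flows}
  There are infinitely many pairwise non-commensurable smooth Anosov
  flows on closed four-manifolds, none of which is commensurable to a
  suspension or to a flow $\phi_f$ with $f$ a minimal Cannon--Thurston
  map that comes from a flow.
\end{maintheorem}

\noindent
The non-suspension examples of~\cite{FMP} are all commensurable to flows
$\phi_f$ of the excluded kind. Theorem~\ref{thm:flows} is deduced in
Section~\ref{sec:flows} from a statement about curves.

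\begin{maintheorem}\label{thm:curve}
  For every $m\ge2$ there exist a closed orientable hyperbolic
  three-manifold and a minimal Cannon--Thurston map $f:S\to S^2$ for it
  such that
  \begin{enumerate}
  \item Lebesgue almost every point of $S^2$ has exactly one preimage;
  \item every open arc of $S$ contains $m$ points which cross pairwise.
  \end{enumerate}
  The map $f$ is not a uniform limit of embeddings and does not come from
  a flow.
\end{maintheorem}

\noindent
We know of no earlier invariant curve for a closed hyperbolic
three-manifold which has been shown to cross itself.

The manifold is glued from two books of $I$-bundles. The fundamental
group of a book does not record the cyclic order of the pages around the
binding, a fact exploited for a different purpose by Anderson and
Canary~\cite{AC}. In Section~\ref{sec:book} we let this group act on a
circle which visits the pages in an order different from their order in
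space. This produces the crossings. The order is chosen so that each
boundary surface of the book still sees its usual circle at infinity.
Consequently the actions of two books can be joined, whichever
orientation preserving maps are used to glue their boundaries, provided
that the bindings intersect. The joining is done by a combination theorem
for Cannon--Thurston maps, proved in Section~\ref{sec:trees}. Combining
circle actions by blowing up orbits is an idea which goes back to
Kova\v{c}evi\'c~\cite{Ko}; here the two actions are joined along a whole
circle and the map to the sphere is carried along.
Section~\ref{sec:curve} completes the proof of Theorem~\ref{thm:curve}.

We do not obtain a classification of Cannon--Thurston maps. Two natural
questions remain. Must a closed hyperbolic three-manifold with a
Cannon--Thurston map carry a quasigeodesic flow? Does every closed
hyperbolic three-manifold have a finite cover with a self-crossing
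Cannon--Thurston map?

Two further ingredients are taken from the literature. The first provides
the Anosov flows.

\begin{theorem}[{\cite[Theorem 1.2, Corollary 1.5, Lemma 3.2]{FMP}}]
  \label{thm:fmp}
  Let $f$ be a minimal Cannon--Thurston map for a closed hyperbolic
  three-manifold. Then $\phi_f$ is a topological Anosov flow, its weak
  stable leaves are the horizontal leaves, and it has a closed orbit. The
  fibres of $f$ have bounded cardinality. If almost every point of $S^2$
  has a single preimage, then $\phi_f$ is orbit equivalent to a smooth
  Anosov flow.
\end{theorem}

\noindent
The second describes the curves which come from flows. A flow on $M$ is
\emph{quasigeodesic} if its orbits lift to quasigeodesics of $\bH^3$.

\begin{theorem}[\cite{Ca,Fr}]\label{thm:frankel}
  For a quasigeodesic flow on $M$, the lifted orbits are uniform
  quasigeodesics and the lifted flow is a product over its orbit space
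  $\mathcal O$, which is a plane. There is a $\Gamma$-equivariant
  compactification of $\mathcal O$ to a closed disk to which the two
  endpoint maps $e^\pm:\mathcal O\to S^2$ extend continuously. The
  extensions agree on the boundary circle, where they define a
  Cannon--Thurston map.
\end{theorem}

\begin{lemma}\label{lem:obstruction}
  A Cannon--Thurston map with two points that cross is not a uniform
  limit of embeddings and does not come from a flow.
\end{lemma}

\begin{proof}
  Suppose that $x,x'$ cross, and work in the corresponding chart. Choose
  disjoint closed arcs $I,I'$ about $x,x'$ whose images, apart from the
  origin, lie in the quadrants given by the definition. Take $\eta>0$
  such that the images of the four endpoints are at distance more than
  $2\eta$ from the axes.

  Let $C$ be a continuum in the $\eta$-neighbourhood of $f(I)$ which
  passes within $\eta$ of the images of both endpoints of $I$. Let $C'$
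  be such a continuum for $I'$. We claim that $C\cap C'\neq\emptyset$.
  From each of the four points just mentioned, draw the ray in the
  diagonal direction of its quadrant. These rays stay more than $\eta$
  away from the axes, so the rays attached to $C$ miss $C'$ and its rays,
  and vice versa. The two enlarged sets are closed and connected, and
  they join linked pairs of directions at infinity. Hence they meet,
  which proves the claim. In particular no embedding is uniformly close
  to $f$.

  Now suppose that $f$ comes from a flow. Crossing points project to
  crossing points under a covering of the circle, so we may assume that
  $f$ is the map of Theorem~\ref{thm:frankel}. Let
  $s:\mathcal O\to\bH^3$ be a continuous section of the lifted flow. It
  is injective, and $s(p)$ is within a bounded distance of the geodesic
  from $e^-(p)$ to $e^+(p)$. So, in the ball model, $s$ extends
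  continuously to the closed disk with boundary value $f$.

  Take disjoint collars $I\times[0,\delta]$ and $I'\times[0,\delta]$ in
  the disk, so thin that the radial projection of $s(y,t)$ is within
  $\eta$ of $f(y)$. For $r$ close to $1$ the level set $\{|s|=r\}$
  separates the two long sides of each collar, and therefore contains a
  continuum joining the two short sides. The images of these two continua
  are disjoint subsets of the sphere of radius $r$. Their radial
  projections contradict the claim.
\end{proof}

\section{Cannon--Thurston maps for trees of circles}
\label{sec:trees}

This section contains the combination theorem. Throughout it $\Gamma$ is
a hyperbolic group which acts minimally and without inversions on a tree
$T$, with finitely many orbits of edges and with quasiconvex edge
stabilizers. For a vertex or edge $a$ let
$\Lambda_a\subset\partial\Gamma$ be the limit set of its stabilizer. For
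an edge $e=vw$, the \emph{branch} $T_e^w$ is the component containing $w$
of the complement of the open edge. Let $L_e^w$ be the closure of the
union of the sets $\Lambda_u$ over the vertices $u$ of $T_e^w$. We fix a
vertex $o$ and a visual metric on $\partial\Gamma$. The following is
standard (compare~\cite[\S1]{Bo}).

\begin{lemma}\label{lem:limit}
  \begin{enumerate}
  \item For every edge $e=vw$ we have $L_e^v\cap L_e^w=\Lambda_e$.
  \item For every $\epsilon>0$, only finitely many branches $T_e^w$ not
    containing $o$ satisfy $\operatorname{diam}L_e^w>\epsilon$.
  \end{enumerate}
\end{lemma}

\begin{proof}
  Map a Cayley graph to $T$ by $g\mapsto go$, linearly on edges. This map
  is onto by minimality. Let $Z_e$ be the preimage of the midpoint of
  $e$. The stabilizer of $e$ has finitely many orbits on $Z_e$. Hence the
  sets $Z_e$ are uniformly quasiconvex, and the limit set of $Z_e$ is
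  $\Lambda_e$. A bounded set meets only finitely many of them.

  The set $Z_e$ separates the Cayley graph into two sides, whose limit
  sets contain $L_e^v$ and $L_e^w$ respectively. If two sequences on
  opposite sides converge to $\xi$, then the geodesics between them meet
  $Z_e$ at points converging to $\xi$. This proves (1). A geodesic from
  $1$ to the far side of $Z_e$ meets $Z_e$, and so passes uniformly close
  to a point of $Z_e$ nearest to $1$. Therefore
  $\operatorname{diam}L_e^w$ is exponentially small in $d(1,Z_e)$, which
  gives (2).
\end{proof}

A map of oriented circles is \emph{monotone} if it is continuous, has
degree one and has connected fibres. A \emph{tree of circles} over $T$
consists of the following data.
\begin{itemize}
\item For each vertex or edge $a$, an oriented circle $S_a$ and a
  continuous map $f_a:S_a\to\Lambda_a$.
\item For each edge $e$ and endpoint $v$ of $e$, a monotone map
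  $p_{ve}:S_v\to S_e$.
\item An action of $\Gamma$ by orientation preserving homeomorphisms
  $g:S_a\to S_{ga}$, for which all these maps are equivariant.
\end{itemize}
Let $B_{ve}\subset S_e$ be the set of points whose fibre under $p_{ve}$
is a nondegenerate arc, and let $U_{ve}\subset S_v$ be the union of the
interiors of these arcs. We impose three conditions on every edge $e=vw$,
with its endpoints taken in either order.
\begin{itemize}
\item[(C1)] $f_v=f_e\circ p_{ve}$ on $S_v\setminus U_{ve}$.
\item[(C2)] $B_{ve}\cap B_{we}=\emptyset$.
\item[(C3)] $p_{ve}^{-1}(B_{we})\subset U_{ve'}$ for every edge $e'\ne e$
  at $v$.
\end{itemize}
Condition (C1) says that the curve $f_v$ follows the curve $f_e$, except
that it makes a closed excursion at each point of $B_{ve}$. For a subtree
$A\subset T$ let
\[
  S_A=\Big\{(x_v)\in\prod_{v\in A}S_v:\ p_{ve}(x_v)=p_{we}(x_w)
  \text{ for every edge $e=vw$ of $A$}\Big\},
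\]
and let $\pi_v$ denote the projection to $S_v$. A point $z\in S_v$ is
\emph{plain} if $p_{ve}(z)\notin B_{we}$ for every edge $e=vw$ at $v$.
Given $x\in S_T$ and an edge $e=vw$, we draw an \emph{arrow} $v\to w$ if
$x_w\in U_{we}$.

\begin{proposition}\label{prop:comb}
  Under (C1)--(C3) the space $S=S_T$ is a circle and the maps $\pi_v$ are
  monotone. There is a continuous $\Gamma$-equivariant map
  $f:S\to\partial\Gamma$ with the following properties.
  \begin{enumerate}
  \item If $x$ has no arrow leaving $v$, then $f(x)=f_v(x_v)$.
  \item If $x$ has an arrow $v\to w$ along $e$, then $f(x)\in L_e^w$.
  \item A plain point of $S_v$ has exactly one preimage $x\in S$, and $x$
    has no arrow leaving $v$.
  \end{enumerate}
\end{proposition}

\begin{proof}
  We start with an observation.
  \begin{itemize}
  \item[$(\ast)$] If $v\in A$, $z\in S_v$, and $p_{ve}(z)\notin B_{we}$
    for every edge $e=vw$ of $A$, then $z$ has exactly one preimage in
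    $S_A$.
  \end{itemize}
  Indeed, for each such edge there is exactly one admissible $x_w$, and
  $x_w\notin U_{we}$. By (C3) at $w$ we have
  $p_{we''}(x_w)\notin B_{ue''}$ for every other edge $e''=wu$. We can
  therefore continue outwards by induction. This proves $(\ast)$. An
  arrow $v\to w$ forces $p_{ve}(x_v)\in B_{we}$, so item (3) follows.

  \emph{The circle.} We show by induction that $S_A$ is a circle with
  monotone projections when $A$ is finite. Add an edge $e=vw$ with
  $v\in A$ and $w\notin A$. The new space is the fibre product of the
  monotone maps $q=p_{ve}\circ\pi_v:S_A\to S_e$ and $p=p_{we}$. Let
  $y\in B_{we}$. By (C2), $y$ has a single preimage $z\in S_v$, and
  $z\notin U_{ve}$. By (C3), applied to the other edges at $v$, the point
  $z$ satisfies the hypothesis of $(\ast)$. Thus no point of $S_e$ has a
  nondegenerate fibre under both $q$ and $p$.

  Lift $q$ and $p$ to nondecreasing maps $\tilde q,\tilde p$ of $\bR$
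  which commute with the unit translation. By what we have just shown,
  the set $\{(s,t):\tilde q(s)=\tilde p(t)\}$ is totally ordered by the
  product order. So $s+t$ maps it homeomorphically onto $\bR$. Its
  quotient by the translation $(1,1)$ is the fibre product, which is
  therefore a circle with monotone projections to $S_A$ and $S_w$.
  Finally, $S$ is the inverse limit of the $S_A$ along an exhaustion of
  $T$ by finite subtrees. An inverse limit of circles under monotone maps
  is a circle, with monotone projections~\cite{Cap}. The group $\Gamma$
  acts on $S$ coordinatewise.

  \emph{The map.} Fix $x\in S$. By (C2) no edge carries both arrows. If
  $v\to w$, then by (C3) every other edge at $v$ carries an arrow towards
  $v$. By induction, all the edges of the branch behind $v$ then carry
  arrows pointing towards $v$.

  Let $A$ be a finite subtree. Call $u\in A$ a \emph{sink} in $A$ if no
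  arrow goes from $u$ to a vertex of $A$. Following arrows leads to a
  sink. By the previous paragraph, every arrow within $A$ points towards
  every sink. Hence the edges between two sinks carry no arrows. Across
  an edge $vw$ without an arrow, $f_v(x_v)=f_w(x_w)$ by (C1). So
  \[
    f^A(x):=f_u(x_u),\qquad u\text{ a sink of $x$ in $A$},
  \]
  is well defined. The set of $x$ for which a given $u$ is a sink in $A$
  is closed, since the sets $U_{we}$ are open. These finitely many closed
  sets cover $S$, and so $f^A$ is continuous.

  Let $o\in A\subset A'$, and let $u$ be a sink of $x$ in $A$. If $u$ is
  also a sink in $A'$, then $f^{A'}(x)=f^A(x)$. Otherwise there is an
  arrow $u\to w$ along an edge $e$ with $w\in A'\setminus A$. Then
  $x_u\notin U_{ue}$, so $f^A(x)\in\Lambda_e\subset L_e^w$ by (C1).
  Following the arrows from $w$ shows that $f^{A'}(x)\in L_e^w$ as well.
  By Lemma~\ref{lem:limit}(2), the maps $f^A$ converge uniformly as $A$
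  exhausts $T$, to a limit $f$ which does not depend on the exhaustion.
  The limit is equivariant because $f^{gA}\circ g=g\circ f^A$. Items (1)
  and (2) hold for $f^A$ whenever $A$ contains the vertices concerned,
  and hence they hold for $f$.
\end{proof}

\section{Books with shuffled pages}
\label{sec:book}

In this section we build the circles which will sit at the vertices of
the tree. Fix $m\ge2$ and put $k=4m+1$. Let $P_i$, for $i\in\bZ/2k$, be
copies of a hyperbolic one-holed torus with geodesic boundary. Identify
their boundaries isometrically with a single oriented circle $c$, and
call the resulting complex $X$. Orient $P_i$ so that
$\partial P_i=(-1)^ic$. The union of an even and an odd $P_i$ is then a
closed oriented hyperbolic surface.

Let $W$ be the \emph{book} obtained by attaching the thickened surfaces
$P_i\times[-1,1]$ to the solid torus $c\times D^2$ along parallel annuli,
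in the cyclic order $0,1,\dots,2k-1$. This is a compact orientable
irreducible three-manifold which contains $X$ as a spine. Its boundary
components $N_i$ are incompressible and are naturally identified with the
surfaces $P_i\cup P_{i+1}$. We orient $N_i$ by means of this
identification.

Put $G=\pi_1W=\pi_1X$. The universal cover $\widetilde X$ is
$\mathrm{CAT}(-1)$, so $G$ is hyperbolic and
$\partial G=\partial\widetilde X$. The lifts of the $P_i$ are called
\emph{pages}, and the lifts of $c$ are called \emph{bindings}. They are
convex. Pages and bindings are the vertices of a bipartite tree $\cT$,
and Lemma~\ref{lem:limit} applies to the action of $G$ on $\cT$. Each
binding meets exactly one page of each label $i$.

A \emph{sheet} is a lift to $\widetilde X$ of one of the surfaces
$P_i\cup P_{i+1}$. Sheets correspond to the boundary components of the
universal cover of $W$. A sheet $\Pi$ is an oriented hyperbolic plane,
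and its pages and bindings form a subtree $\cT_\Pi$. Two pages of $\Pi$
at a common binding determine $i$, and hence determine $\Pi$. Therefore
\begin{equation}\label{eq:sheets}
  \cT_\Pi\cap\cT_{\Pi'}\text{ contains at most one page when }\Pi\ne\Pi'.
\end{equation}

We now assemble the same pages into a plane. For each binding take a
regular ideal hyperbolic $2k$-gon, and label its sides, in the positive
direction, by
\begin{equation}\label{eq:order}
  0,\ k,\ 2,\ 2+k,\ 4,\ 4+k,\ \dots,\ 2k-2,\ 2k-2+k \pmod{2k}.
\end{equation}
Since $k$ is odd, each label occurs once and the parities alternate. Glue
the side labelled $i$ isometrically to the corresponding boundary line of
the page labelled $i$ at this binding, so that the orientations of the
polygon and the page agree. The result is a simply connected hyperbolic
surface $Y$. It is complete, because distinct boundary lines of a page
are a definite distance apart. So $Y$ is a hyperbolic plane, and we let
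$S_G$ be its circle at infinity.

A point of $S_G$ is of exactly one of three kinds, and we use this to
give it a \emph{location}.
\begin{itemize}
\item A vertex of a polygon is located at the corresponding binding.
\item Any other ideal point of a page is located at that page.
\item Any remaining point is the limit of a nested sequence of sides, and
  is located at the corresponding end of $\cT$. Each end is the location
  of exactly one point.
\end{itemize}
A vertex of a polygon is an ideal point of two pages. They have opposite
parities, so the vertex represents the same endpoint of the binding in
both. Going around the polygon, the vertices represent the two endpoints
alternately.

The group $G$ permutes the pages, the bindings and the ends of $\cT$, and
it preserves labels. It therefore permutes the points of $S_G$. The
cyclic order of three points can be read in the page or polygon which is
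the median of their locations, and $G$ preserves the cyclic order around
each page and each polygon. Thus $G$ acts on $S_G$ by orientation
preserving homeomorphisms.

Define $f_G:S_G\to\partial G$ as follows. An ideal point of a page is
sent to the same ideal point of that page in $\widetilde X$. A point
located at an end is sent to the single point common to the sets $L_e^w$
of the branches containing that end. The map $f_G$ is equivariant, and
$f_G(x)\in L_e^w$ whenever $T_e^w$ is a branch of $\cT$ containing the
location of $x$.

\begin{lemma}\label{lem:bookmap}
  The map $f_G$ is continuous. If $x\ne x'$ and $f_G(x)=f_G(x')$, then
  $x$ and $x'$ are vertices of the same polygon.
\end{lemma}

\begin{proof}
  Continuity at a point located at an end follows from
  Lemma~\ref{lem:limit}(2). Let $x$ be an ideal point of a page $P$, and
  let $x_n\to x$. If $x$ is a vertex of a polygon, we treat its two sides
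  separately, and take for $P$ the page on the side which contains the
  $x_n$. The map $f_G$ is continuous on the ideal boundary of $P$, so we
  may assume that $x_n$ lies beyond a boundary line $\ell_n$ of $P$. Each
  line occurs only finitely often, and so the endpoints of $\ell_n$
  converge to $x$. By Lemma~\ref{lem:limit}(2), the distance between
  $f_G(x_n)$ and the images of these endpoints tends to zero. Hence
  $f_G(x_n)\to f_G(x)$.

  Suppose that $x\ne x'$ have the same image $\xi$. They are not located
  at the same page, since $f_G$ is injective on the ideal boundary of a
  page. Suppose that their locations differ. By Lemma~\ref{lem:limit}(1),
  $\xi$ is an endpoint of every binding on the path between the two
  locations. Two boundary lines of a page have no common endpoint, so
  this path does not pass through a page. Therefore one of the two points
  is located at a page and has the same image as an endpoint of a
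  boundary line of that page. This is impossible.
\end{proof}

The next lemma is the reason for requiring that the parities
in~\eqref{eq:order} alternate. We regard the circle $\partial\Pi$ as a
subset of $\partial G$.

\begin{lemma}\label{lem:sheet}
  For each sheet $\Pi$ there is a monotone map $p_\Pi:S_G\to\partial\Pi$,
  depending equivariantly on $\Pi$, with the following properties. Let
  $U_\Pi$ be the union of the interiors of its nondegenerate fibres.
  \begin{enumerate}
  \item The complement of $U_\Pi$ consists of the ideal points of the
    pages of $\Pi$ and the points located at ends of $\cT_\Pi$. On this
    set $p_\Pi=f_G$.
  \item Every nondegenerate fibre lies over an endpoint of a binding of
    $\Pi$.
  \end{enumerate}
\end{lemma}

\begin{proof}
  Let $\Pi$ be a lift of $P_i\cup P_{i+1}$, and put $p_\Pi=f_G$ on the
  set described in (1). This set is mapped onto $\partial\Pi$. Consider
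  the polygon of a binding of $\Pi$. Removing the sides $i$ and $i+1$
  leaves two runs of consecutive sides, one of which may be empty. Since
  $i$ and $i+1$ have opposite parities, each run has even length. So the
  two extreme vertices of a run represent the same endpoint of the
  binding. Let $p_\Pi$ send the whole arc of $S_G$ beyond the run to this
  endpoint. This defines $p_\Pi$ on all of $S_G$.

  The plane $\Pi$ is obtained from its pages in $Y$, with the same
  orientations, by deleting each polygon between them and gluing the
  sides $i$ and $i+1$ directly. The cyclic order of three distinct points
  of $\partial\Pi$ can be read in a single page of $\Pi$, and the same
  page gives the same cyclic order for their preimages in $S_G$. Thus
  $p_\Pi$ is a surjection which weakly preserves cyclic order, and so it
  is monotone. By Lemma~\ref{lem:bookmap}, its nondegenerate fibres are
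  exactly the arcs beyond the nonempty runs.
\end{proof}

\section{Self-crossing curves}
\label{sec:curve}

We can now prove Theorem~\ref{thm:curve}. Let $W'$ be a second copy of
$W$, with boundary components $N_i'$. Each $N_i$ contains a copy of the
curve $c$, and each $N'_i$ contains a copy of the corresponding curve
$c'$. Choose orientation preserving diffeomorphisms $h_i:N_i\to N_i'$
such that $c$ and $h_i^{-1}(c')$ fill $N_i$. A high power of a
pseudo-Anosov map will do. Let $M$ be the closed orientable manifold
obtained by gluing $W$ to $W'$ with the maps $h_i$. Put
$\Gamma=\pi_1M$, and let $T$ be the tree dual to the lifts of the
surfaces $N_i$.

A vertex $v$ of $T$ is a copy of the universal cover of a book. It has a
spine $\widetilde X_v$ and a tree $\cT_v$, and the edges at $v$
correspond to the sheets of $\widetilde X_v$. An edge $e=vw$ is a plane
$\Pi_e$ which is identified with a sheet on either side. It contains two
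families of lines, the bindings of $v$ and the bindings of $w$.

\begin{lemma}\label{lem:hyp}
  The manifold $M$ is hyperbolic, and every finitely generated subgroup
  of a vertex stabilizer is quasiconvex in $\Gamma$.
\end{lemma}

\begin{proof}
  Suppose that $g\ne1$ fixes $e=vw$ and another edge $e'$ at $v$. Then
  $g$ preserves the two corresponding subtrees of $\cT_v$.
  By~\eqref{eq:sheets} these are disjoint or have bounded intersection,
  so $g$ fixes a vertex of the subtree of $\Pi_e$. Hence the loop $g$ can
  be homotoped, within its surface, off the curve covered by the bindings
  of $v$. If $g$ also fixed another edge at $w$, the same would hold for
  the bindings of $w$. This is impossible because the two curves fill. So
  no nontrivial element fixes a path of three edges in $T$.

  A subgroup isomorphic to $\bZ^2$ would fix a vertex or preserve a line.
  The first is excluded because $G$ is hyperbolic. The second is excluded
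  because some nontrivial element would fix the line pointwise. As $M$ is
  irreducible and Haken, it is hyperbolic by Thurston's
  theorem~\cite{Th,Ka}.

  By the tameness and covering theorems~\cite{Ag,CG,Can}, a finitely
  generated subgroup of $\Gamma$ which is not quasiconvex is a virtual
  fibre. It then contains a nontrivial normal subgroup of a finite index
  subgroup of $\Gamma$. If it fixed a vertex, this normal subgroup would
  fix an unbounded subset of $T$, contrary to the first paragraph.
\end{proof}

We may therefore identify $\partial\Gamma$ with $S^2$,
$\partial\widetilde X_v$ with $\Lambda_v$, and $\partial\Pi_e$ with
$\Lambda_e$. Let $S_v$ and $f_v$ be the circle and the map of
Section~\ref{sec:book} for the vertex $v$. Let $S_e=\partial\Pi_e$, with
$f_e$ the inclusion. The two sides of $e$ give $S_e$ the same
orientation, because the $h_i$ preserve orientation. Let $p_{ve}$ be the
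map of Lemma~\ref{lem:sheet}. This is a tree of circles, and it satisfies
(C1).

\begin{lemma}\label{lem:check}
  Let $e=vw$, and let $y\in S_e$ be an endpoint of a binding of $w$. Then
  $p_{ve}^{-1}(y)$ is a single point $z$, located at an end of $\cT_v$.
  We have $z\notin U_{ve}$, and $z\in U_{ve'}$ for every other edge $e'$
  at $v$. Consequently (C2) and (C3) hold, and every point of $S_v$ which
  is not located at an end is plain.
\end{lemma}

\begin{proof}
  The two curves in the surface covered by $\Pi_e$ intersect essentially.
  So a binding of $w$ in $\Pi_e$ crosses infinitely many bindings of $v$
  in each direction, and $y$ corresponds to an end of the subtree of
  $\Pi_e$ in $\cT_v$. By Lemma~\ref{lem:sheet}, its fibre is the point
  $z$ located at that end, and $z\notin U_{ve}$. By~\eqref{eq:sheets}
  this end belongs to the subtree of no other sheet, so $z\in U_{ve'}$
  for $e'\ne e$. The last assertions follow because $B_{we}$ consists of
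  endpoints of bindings of $w$.
\end{proof}

Let $f:S\to S^2$ be the Cannon--Thurston map given by
Proposition~\ref{prop:comb}. We shall twice use the following fact. For
an edge $e=vw$ and a point $z\in S_v$,
\begin{equation}\label{eq:avoid}
  \text{if $z$ is located at an end and $z\in U_{ve}$, then }
  f_v(z)\notin L_e^w .
\end{equation}
Indeed, $\Lambda_v\cap L_e^w=\Lambda_e=f_v(S_v\setminus U_{ve})$, while
$z$ is the only preimage of $f_v(z)$ in $S_v$ by
Lemma~\ref{lem:bookmap}. Call $x\in S$ \emph{simple} if
$f^{-1}(f(x))=\{x\}$.

\begin{lemma}\label{lem:simple}
  Simple points are dense in $S$. The action on $S$ is minimal, and
  almost every point of $S^2$ has exactly one preimage.
\end{lemma}

\begin{proof}
  Let $\alpha\subset S$ be a nondegenerate arc. Some $\pi_v$ is not
  constant on $\alpha$, so $\pi_v(\alpha)$ contains an open arc. Every
  open arc of $S_v$ contains the whole arc beyond some side of some
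  polygon. Hence $\pi_v(\alpha)$ contains a point $z$ located at the end
  of a ray in $\cT_v$ which eventually passes, at every binding, from a
  page labelled $j$ to the page labelled $j+k$. This end belongs to no
  sheet, so $z\in U_{ve}$ for every edge $e$ at $v$. By (C2) the point
  $z$ is plain. Its unique preimage $x$ lies in $\alpha$, and
  $f(x)=f_v(z)$.

  Suppose that $f(x')=f(x)$. By~\eqref{eq:avoid} and
  Proposition~\ref{prop:comb}(2), $x'$ has no arrow leaving $v$. So
  $f_v(x'_v)=f_v(z)$, which gives $x'_v=z$ and then $x'=x$. Thus $x$ is
  simple.

  A nonempty closed invariant subset of $S$ is mapped onto $S^2$, since
  $\Gamma$ acts minimally on $S^2$. It therefore contains all the simple
  points, and so it is the whole of $S$.

  Fix a simple point $x_0$, and put $\eta=f(x_0)$. Fix $\zeta\ne\eta$ in
  $S^2$. The geodesic flow of $M$ is ergodic, so for almost every
  $\xi\in S^2$ a geodesic ray towards $\xi$ projects to a dense ray in
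  the unit tangent bundle. For such a $\xi$ there are $g_n\in\Gamma$ with
  $g_n\xi\to\eta$ and $g_n\xi'\to\zeta$ for every $\xi'\ne\xi$. Suppose
  that $\xi$ has two preimages $x\ne x'$. Then $g_nx$ and $g_nx'$ both
  converge to $x_0$. Along a subsequence, the images under $g_n$ of one
  of the two arcs between $x$ and $x'$ shrink to $x_0$. This arc contains
  a simple point $y$, and $f(y)\ne\xi$. Then $g_nf(y)=f(g_ny)$ converges
  both to $\zeta$ and to $\eta$, which is absurd.
\end{proof}

It remains to find the crossings. Fix a vertex $v$ and a binding $b$ of
$\widetilde X_v$, with endpoints $\omega$ and $\omega'$. For each label
$i$ we use the following notation.
\begin{itemize}
\item $\widetilde P_i$ is the page at $b$ labelled $i$.
\item $I_i\subset S_v$ is the open arc beyond the side $i$ of the polygon
  of $b$, and $J_i=\pi_v^{-1}(I_i)$ is the corresponding open arc of $S$.
\item $L_i\subset\Lambda_v$ is the limit set of the branch of $\cT_v$
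  which leaves $b$ through $\widetilde P_i$.
\item $\Sigma_i$ is the lift through $b$ of the closed embedded surface
  $P_i\cup P_{i+k}$, and $\Theta_i\subset L_i\cup L_{i+k}$ is its limit
  set.
\end{itemize}
By Lemmas~\ref{lem:limit} and~\ref{lem:bookmap},
\begin{equation}\label{eq:lunes}
  L_i\cap L_j=\{\omega,\omega'\}\quad(i\ne j),\qquad
  f_v(I_i)\subset L_i\setminus\{\omega,\omega'\}.
\end{equation}
By Lemma~\ref{lem:hyp} the surface $P_i\cup P_{i+k}$ is quasi-Fuchsian.
Hence $\Theta_i$ is a Jordan curve, and the two sides of the plane
$\Sigma_i$ in $\bH^3$ abut the two different components of
$S^2\setminus\Theta_i$.

\begin{lemma}\label{lem:miss}
  If neither $j$ nor $j+k$ belongs to $\{i-1,i,i+1\}$, then $f(J_i)$ is
  contained in the component of $S^2\setminus\Theta_j$ which lies on the
  same side of $\Sigma_j$ as $\widetilde P_i$.
\end{lemma}

\begin{proof}
  Let $x\in J_i$. We first show that $f(x)\notin\Theta_j$. If no arrow
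  leaves $v$, then $f(x)\in f_v(I_i)$ and this follows
  from~\eqref{eq:lunes}.

  Suppose that there is an arrow $v\to w$ along $e$, and that
  $\xi=f(x)$ lies in $\Theta_j$. Then
  $\xi\in L_e^w\cap\Lambda_v=\Lambda_e$. Since $x_v\in I_i$ and
  $x_v\notin U_{ve}$, the sheet $\Pi_e$ has a page in the branch through
  $\widetilde P_i$. Either the sheet stays in this branch, or it passes
  through $b$ to the page labelled $i\pm1$. In both cases
  $\Lambda_e\subset L_{i-1}\cup L_i\cup L_{i+1}$. By~\eqref{eq:lunes},
  $\xi$ is an endpoint of $b$. As
  $\xi\in\Lambda_e=f_v(S_v\setminus U_{ve})$, Lemmas~\ref{lem:bookmap}
  and~\ref{lem:sheet} show that $b$ is a binding of $\Pi_e$.

  Now apply Lemma~\ref{lem:check} with $v$ and $w$ exchanged. It gives
  $\xi=f_w(z)$, where $z\in S_w$ is located at an end, $z\notin U_{we}$,
  and $z\in U_{we''}$ for all the other edges $e''$ at $w$.
  By~\eqref{eq:avoid} and Proposition~\ref{prop:comb}(2), no arrow of $x$
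  leaves $w$ along any such $e''$. No arrow leaves $w$ along $e$ either,
  since $v\to w$. Therefore $f_w(x_w)=\xi$, and so $x_w=z$ by
  Lemma~\ref{lem:bookmap}. But the arrow $v\to w$ means that
  $x_w\in U_{we}$. This contradiction shows that $f(J_i)$ misses
  $\Theta_j$.

  The set $f(J_i)$ is connected, so it lies in one component of
  $S^2\setminus\Theta_j$. A point of $S_v$ located at $\widetilde P_i$
  belongs to $I_i$ and is plain. Hence $f(J_i)$ contains a limit point of
  $\widetilde P_i$. As $\widetilde P_i\setminus b$ is connected and
  disjoint from $\Sigma_j$, this identifies the component.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:curve}]
  Minimality and item (1) are given by Lemma~\ref{lem:simple}.

  By~\eqref{eq:order}, for even $i$ the sides $i$ and $i+k$ of the
  polygon of $b$ are consecutive. The vertices between these pairs of
  sides all represent the same endpoint of $b$, say $\omega$. They are
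  plain by Lemma~\ref{lem:check}. So for each even $i$ there is a point
  $x^i\in S$ with $f(x^i)=\omega$, which has the arc $J_i$ on one side
  and the arc $J_{i+k}$ on the other. We claim that the $m$ points
  \[
    x^2,\ x^6,\ \dots,\ x^{4m-2}
  \]
  cross pairwise.

  Let $i<i'$ be two of these indices, and put $j=i+2$. The labels
  \[
    0,\quad i,\quad j,\quad i',\quad k,\quad i+k,\quad j+k,\quad i'+k
  \]
  occur in this cyclic order around $b$ in the three-manifold, and
  consecutive ones differ by at least $2$. By Lemma~\ref{lem:miss}:
  \begin{itemize}
  \item $\Theta_0$ separates $f(J_i)\cup f(J_{i'})$ from
    $f(J_{i+k})\cup f(J_{i'+k})$;
  \item $\Theta_j$ separates $f(J_{i'})\cup f(J_{i+k})$ from
    $f(J_{i'+k})\cup f(J_i)$.
  \end{itemize}
  By~\eqref{eq:lunes} the Jordan curves $\Theta_0$ and $\Theta_j$ meet
  only at $\omega$ and $\omega'$. Their union consists of four arcs from
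  $\omega$ to $\omega'$. All four combinations of sides occur, so the
  arcs of $\Theta_0$ alternate with those of $\Theta_j$. By the
  Schoenflies theorem there is a homeomorphism
  $S^2\setminus\{\omega'\}\to\bR^2$ which takes $\omega$ to the origin
  and the two curves to the axes. It takes $f(J_i)$ and $f(J_{i+k})$ into
  opposite open quadrants, and $f(J_{i'})$ and $f(J_{i'+k})$ into the
  other two. This proves the claim.

  Given an open arc of $S$, choose a simple point $y$ in it and another
  simple point $y'$ of $S$. Since the pairs of fixed points of elements
  of $\Gamma$ are dense in $S^2\times S^2$, there are $g_n\in\Gamma$ with
  $g_n\xi\to f(y)$ for every $\xi\ne f(y')$. We have $\omega\ne f(y')$,
  so $g_nx^i\to y$ for each $i$. Translates of crossing points cross,
  which gives item (2). The final assertion of the theorem follows from
  Lemma~\ref{lem:obstruction}.
\end{proof}

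\section{New Anosov flows}
\label{sec:flows}

To deduce Theorem~\ref{thm:flows} we show that crossings can be read from
the Anosov flow. For a minimal Cannon--Thurston map $f$, let $\crs(f)$ be
the largest cardinality of a set of points of $S$ which cross pairwise.
It is finite by Theorem~\ref{thm:fmp}. It equals $1$ if $f$ comes from a
flow, by Lemma~\ref{lem:obstruction}.

\begin{lemma}\label{lem:invariant}
  Let $f$ and $f'$ be minimal Cannon--Thurston maps for closed hyperbolic
  three-manifolds. If $\phi_f$ and $\phi_{f'}$ are commensurable, then
  $\crs(f)=\crs(f')$.
\end{lemma}

\begin{proof}
  Lift the maps to $\tilde f,\tilde f':\bR\to S^2$. Two points of $\bR$
  which cross cannot differ by a deck translation, since they are
  approached through different quadrants. So $\crs(f)$ and $\crs(f')$ can
  be computed from the lifts. It is therefore enough to find
  homeomorphisms $h$ of $\bR$ and $H$ of $S^2$ such that
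  $\tilde f'\circ h=H\circ\tilde f$.

  An orbit equivalence of finite covers gives an isomorphism
  $\theta:\Delta\to\Delta'$ between finite index subgroups of $\pi_1V_f$
  and $\pi_1V_{f'}$. It lifts to a $\theta$-equivariant orbit equivalence
  of the universal covers, each of which is $\bH^3\times\bR$. An orbit
  equivalence takes the pair of weak foliations to the pair of weak
  foliations. Their leaves have dimensions three and two, so it preserves
  the direction of time and the horizontal foliation. Let $h$ be the
  homeomorphism which it induces on the leaf space $\bR$.

  Each of $\Delta$ and $\Delta'$ maps onto a cocompact lattice in
  $\operatorname{Isom}(\bH^3)$ with infinite cyclic kernel. These
  lattices have no nontrivial normal cyclic subgroups. Hence $\theta$
  descends to an isomorphism between them, and this isomorphism is
  induced by a homeomorphism $H$ of $S^2$.

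  Suppose that the leaf $\bH^3\times\{t\}$ contains a lift of a closed
  orbit. Some $g\in\Delta$ translates this lift forwards, and so
  $\tilde f(t)$ is the attracting fixed point of $g$ on $S^2$. The
  element $\theta(g)$ translates the image orbit forwards, and so
  $\tilde f'(h(t))$ is the attracting fixed point of $\theta(g)$. Thus
  $\tilde f'(h(t))=H(\tilde f(t))$. The set of such $t$ is nonempty and
  invariant under $\pi_1V_f$, so it is dense by minimality. By continuity
  the identity holds for all $t$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:flows}]
  For $m\ge2$ let $f_m$ be the map of Theorem~\ref{thm:curve}. By
  Theorem~\ref{thm:fmp}, the flow $\phi_{f_m}$ is orbit equivalent to a
  smooth Anosov flow on a closed four-manifold. We have
  $m\le\crs(f_m)<\infty$. By Lemma~\ref{lem:invariant}, these flows
  represent infinitely many commensurability classes, and none of these
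  classes contains a flow $\phi_f$ with $f$ coming from a flow.

  A suspension Anosov flow in dimension four is the suspension of a
  codimension one Anosov diffeomorphism, which is conjugate to a toral
  automorphism~\cite{Fra,Ne}. Its manifold therefore has solvable
  fundamental group. Every finite index subgroup of $\pi_1V_{f_m}$ maps
  onto a cocompact Kleinian group, and so is not solvable. Hence no
  $\phi_{f_m}$ is commensurable to a suspension.
\end{proof}

\end{document}
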